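\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tC}{\widetilde{C}}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Pic}{Pic}
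\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\im}{im}

\title{Hyper-K\"ahler manifolds of dimension at least twenty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any $n\ge 10$, we prove that a compact hyper-K\"ahler manifold of dimension $2n$ with $b_2\ge 7$ is deformation equivalent to a Hilbert scheme of points on a K3 surface or to a generalised Kummer variety. We show that the fibres of a general Lagrangian fibration come from curves on a K3 or abelian surface, and that the relative Prym varieties which may arise in this way have no smooth model, even after an isogeny and a twist.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation}
Together with tori and Calabi--Yau manifolds, hyper-K\"ahler (HK) manifolds are the building blocks of compact K\"ahler manifolds with vanishing first Chern class. In dimension $2n\ge 4$, all known examples are deformations of the following.
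\begin{enumerate}
\item Beauville's two series \cite{Be}: Hilbert schemes of $n$ points on a K3 surface ($\mathrm{K3}^{[n]}$-type, $b_2=23$) and generalised Kummer varieties ($\mathrm{Kum}_n$-type, $b_2=7$).
\item O'Grady's two manifolds \cite{OG10,OG6}, of dimensions ten ($b_2=24$) and six ($b_2=8$).
\end{enumerate}
The latter are resolutions of singular moduli spaces of sheaves, and that construction stops in dimension ten \cite{KLS}. Whether some other construction goes further is a basic open problem.

\begin{question}\label{q:main}
Does every HK manifold of dimension greater than ten belong to one of Beauville's series?
\end{question}

\subsection*{Lagrangian fibrations}
Sawon \cite{Sa03} proposed to classify HK manifolds through their Lagrangian fibrations. Fibrations by Jacobians were studied by Markushevich \cite{Mk} and Sawon \cite{Sa15}, and a numerical characterisation of $\mathrm{K3}^{[2]}$-type was obtained along these lines in \cite{DHMV}. The programme now applies whenever $b_2\ge5$: the SYZ conjecture has been proved \cite{EM,OA1}, and the base of the fibration is known to be a projective space \cite{OA2,Liu}.

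The strongest result so far in high dimension is due to Fu, Wang and Zheng \cite{FWZ}: for $n\ge 10$ one has $b_2\le 23$, with equality only for $\mathrm{K3}^{[n]}$-type. Assuming $b_2\ge23$, they recover a K3 surface of Picard number one from the cohomology of the fibration over lines. The only relative Prym varieties left to exclude are then those of double planes. For smaller $b_2$ there are many more candidates, including those which produce the singular symplectic varieties of \cite{MT,ASF,BCG}.

\subsection*{Results}
We answer Question~\ref{q:main} in the following range.

\begin{theorem}\label{thm:main}
A HK manifold of dimension $2n\ge 20$ with $b_2\ge 7$ is of $\mathrm{K3}^{[n]}$-type or of $\mathrm{Kum}_n$-type.
\end{theorem}

In each dimension there are finitely many deformation types with $b_2\ge5$, by \cite{EM} and \cite[Theorem B]{EFGMS}. Hence we obtain a finiteness statement across all dimensions.

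\begin{corollary}
Outside Beauville's series, there are only finitely many deformation types of HK manifolds with $b_2\ge7$. They have dimension at most $18$.
\end{corollary}

Theorem~\ref{thm:main} rests on two statements about a very general projective Lagrangian fibration $f\colon X\to B=\PP^n$ in the given deformation class. Let $\V$ be the variation of Hodge structure formed by the groups $\Ho_1(X_x,\Q)$.

\begin{theorem}\label{thm:surface}
There are a surface $S$ and a base-point-free linear system $(\tC_x)_{x\in B}$ on $S$ of one of the following kinds.
\begin{enumerate}
\item[(J)] The surface $S$ is K3 or abelian, the system is complete and birational, and $\V$ is the vanishing homology of the curves $\tC_x$.
\item[(P)] The surface $S$ is K3, with an anti-symplectic involution $\iota$. The system is pulled back from a complete birational system $|C|$ on $Z=S/\iota$, and $\V$ is the anti-invariant homology of the curves $\tC_x$.
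\end{enumerate}
\end{theorem}

This determines the fibres only up to isogeny. The smoothness of $X$ is what removes the second alternative.

\begin{theorem}\label{thm:prym}
Case \textup{(P)} does not occur.
\end{theorem}

We do not settle Question~\ref{q:main} for $6\le n\le 9$, where the root systems $E_6,E_7,E_8$ are not ruled out, nor for $b_2\le6$.

\subsection*{Plan of the paper}
In Section~\ref{sec:fib} we recall what is known about $f$, and prove two constraints on its integral vanishing cycles.

Theorem~\ref{thm:surface} is proved in Sections~\ref{sec:curves} and~\ref{sec:surface}. The route through root systems, cup products and Gauss maps is that of \cite{FWZ}. We use Sections 2 and 3 of that paper, which require only $b_2\ge7$, and give proofs of all later steps. Propositions~\ref{prop:arr} and~\ref{prop:irr} replace the assumption $b_2\ge23$.

Section~\ref{sec:lattice} compares the integral homology of the fibres with that of the curves. Section~\ref{sec:jac} proves Theorem~\ref{thm:main} in case (J), and Section~\ref{sec:prym} proves Theorem~\ref{thm:prym}.

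\subsection*{Notation and conventions}
All varieties are complex. A HK manifold is a simply connected compact K\"ahler manifold whose holomorphic two-forms are the multiples of a symplectic form $\sigma$. We identify $\V$ with its dual by a polarisation, and omit Tate twists. The dual of a subvariety $Y$ of a projective space is $Y^\vee$.

\section{Lagrangian fibrations and vanishing cycles}\label{sec:fib}

In this section we choose a convenient member of the deformation class, and draw two consequences of its smoothness.

\subsection{The general member}
Let $X$ be as in Theorem~\ref{thm:main}. By the results quoted above (see \cite[\S1 and \S\S2.1--2.2]{FWZ}), we may assume that $X$ is projective of Picard number two, that it has a Lagrangian fibration $f\colon X\to B=\PP^n$, and that the transcendental part $T\subset \Ho^2(X,\Q)$ has Hodge group $\mathrm{SO}(T)$. Note that $\dim T\ge5$.

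Let $\Delta$ be the discriminant divisor, $U$ its complement, $\cA\to U$ the abelian scheme of translations, and $\Lambda\subset\V$ the lattice $\Ho_1(X_x,\Z)$. For a meridian $\tau$ around a component of $\Delta$, set
\[
\V_\tau=\im(\tau-1),\qquad \Lambda_\tau=\Lambda\cap\V_\tau .
\]
For a monodromy-invariant lattice $M\subset \V$, let $M^+$ be the set of $v\in\V$ such that $(\tau-1)v\in M$ for all $\tau$.

\begin{theorem}\label{thm:known}
The following hold.
\begin{enumerate}
\item \cite{KV,KOS} The class $f^*\cO(1)$ is primitive and $f$ has no multiple fibres in codimension one. As $X$ has Picard number two, the preimage of a prime divisor is therefore integral.
\item \cite[Lemma 2.2]{FWZ} A general singular fibre has type \textup{I}, \textup{II}, \textup{III} or \textup{IV}. In type \textup{I}, $\tau$ is unipotent and $\dim\V_\tau=1$. In the other types $\dim\V_\tau=2$, and $\tau$ has order $6$, $4$, $3$ respectively.
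\item \cite[Proposition 2.4]{FWZ} The monodromy of $\V$ is Zariski dense in $\mathrm{Sp}_{2n}$.
\item \cite[2.5--2.7]{FWZ} We have $\IH^1(B,\V)\simeq T$. For a general line $\ell$, we have $\IH^1(\ell,\V)=T\oplus W$, with $W$ of type $(1,1)$. As $\ell$ varies, $W$ has finite monodromy group $G$, and is absolutely irreducible if non-zero.
\end{enumerate}
\end{theorem}

We recall two features of the local structure near a general point of a component $\{z=0\}$ of $\Delta$; see \cite{HO,Kim,BS}. First, the smooth locus of $f$ is a torsor under the N\'eron model of $\cA$, whose component group is $\Lambda_\tau/(\tau-1)\Lambda$. Second, $\sigma$ identifies the tangent bundle of $B$ with the canonical extension of the Hodge bundle of $\V$. A flat section $\delta$ of $\V_\CC$ thus gives a closed one-form $\omega_\delta=\int_\delta\sigma$. For a suitable eigenvector $\delta\in\V_\tau\otimes\CC$ we have
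\begin{equation}\label{eq:period}
\omega_\delta=z^{c-1}\bigl(\psi\,dz+O(z)\bigr),\qquad c=1,\ \tfrac56,\ \tfrac34,\ \tfrac23\ \text{ in types I, II, III, IV},
\end{equation}
where $\psi$ is a non-zero holomorphic function on $\{z=0\}$. Accordingly, the unbounded part of the Hodge metric on $B$ is a constant multiple of $|\psi|^2\rho(z)|dz|^2$, where $\rho(z)=-\log|z|$ in type I and $\rho(z)=|z|^{2c-2}$ otherwise.

\subsection{Sections over lines}

\begin{lemma}\label{lem:purity}
Let $O$ be either $B$ or a small ball in $B$. The kernel of $\Lambda\to\Ho_1(f^{-1}O,\Z)$ lies in the sum of the $\Lambda_\tau$, for $\tau$ a meridian in $O$. In particular, $\Lambda=\sum_\tau\Lambda_\tau$.
\end{lemma}

\begin{proof}
Let $\chi\colon\Lambda\to\Q/\Z$ vanish on these $\Lambda_\tau$. At a general point of $\Delta$, the lattice $\Lambda$ surjects onto the first homology of the singular fibre. The kernel lies in $\Lambda_\tau$ by the local invariant cycle theorem. So $\chi$ is a section of $R^1f_*(\Q/\Z)$ away from a subset of codimension two in $O$.

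Since $X$ and $B$ are smooth and $f$ is equidimensional, removing this subset and its preimage does not change $\Ho^1$ or $\Ho^2$. The map $\Ho^2(O,\Q/\Z)\to\Ho^2(f^{-1}O,\Q/\Z)$ is injective by Theorem~\ref{thm:known}(1). By the Leray sequence, $\chi$ comes from $\Ho^1(f^{-1}O,\Q/\Z)$.
\end{proof}

\begin{lemma}\label{lem:twist}
After replacing $X$ by a Tate--Shafarevich twist, we may assume that $f$ has a section over every line.
\end{lemma}

\begin{proof}
Let $\ell$ be a general line, $j\colon \ell\cap U\to\ell$ the inclusion, and $\cA_\ell$ the analytic sheaf of sections of the N\'eron model. Its identity component is $(\Omega^1_B|_\ell)/j_*\Lambda$, and $\Ho^2(\ell,j_*\Lambda)=\Lambda/\sum(\tau-1)\Lambda$. Taking the component groups into account, the cokernel of
\[
\Ho^1(B,\Omega^1_B)\simeq\Ho^1(\ell,\Omega^1_B|_\ell)\longrightarrow\Ho^1(\ell,\cA_\ell)
\]
is $\Lambda/\sum\Lambda_\tau=0$. So the class of the torsor $f^{-1}(\ell)$ lifts to some $\theta\in\Ho^1(B,\Omega^1_B)$. This class is torsion and $W$ has type $(1,1)$, so $\theta$ lies in the image of $T$.

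By \cite{AR,Ab}, the twist of $X$ by $-\theta$ is a projective HK manifold deformation equivalent to $X$. It has the same $\Lambda$ and the same rational Hodge structure on $\Ho^2$, and it has a section over $\ell$. The torsion classes of the torsors vary flatly with $\ell$. Hence there are sections over all general lines, and over all lines by specialisation.
\end{proof}

We make this replacement from now on.

\begin{proposition}\label{prop:sat}
Let $x\in B$ be any point, and $\tau_x$ the monodromy around $x$ along a general line through $x$. Then $\Lambda\cap(\tau_x-1)\V$ lies in the sum of the $\Lambda_\tau$, for $\tau$ a meridian near $x$.
\end{proposition}

\begin{proof}
Let $w=(\tau_x-1)u\in\Lambda$. The vector $u$ defines a torsion section of $\cA$ over a punctured disc. If $s$ is a section of $f$ over the line, then $s+u$ is a branch of an algebraic multisection, so it extends over the disc. The boundaries of the discs $s$ and $s+u$ differ by $\pm w$ in homology. Now apply Lemma~\ref{lem:purity}.
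\end{proof}

\subsection{Torsion sections}
The finite group $\Lambda^+/\Lambda$ consists of the torsion sections of $\cA$. To a component $\Gamma$ of $\Delta$, with meridian $\tau$, we attach the subgroup $I_\Gamma=(\Lambda^+\cap\V_\tau)/\Lambda_\tau$.

\begin{proposition}\label{prop:indep}
For any $m\le n$ distinct components $\Gamma_1,\dots,\Gamma_m$, the sum of the $I_{\Gamma_i}$ is direct.
\end{proposition}

\begin{proof}
We may assume that no $I_{\Gamma_i}$ is zero. Translations by torsion sections fix $\sigma$ and $f^*\cO(1)$. They therefore act trivially on $\Ho^2(X)$, and are biregular. Let $\Sigma_i$ be the closure of the union of the singular loci of the general fibres over $\Gamma_i$. It is invariant and has codimension two. The group $I_{\Gamma_i}$ fixes it pointwise. Indeed, in type I this group lies in the toric part of the N\'eron model. In the other types it acts trivially on the Albanese variety of the fibre, and each Albanese fibre has a single singular point.

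Let $X'$ be a $\Q$-factorial terminalisation of the quotient of $X$ by $\Lambda^+/\Lambda$. Choose a prime exceptional divisor $E_i$ over $\Sigma_i$, and let $h$ be the pullback of an ample class on the quotient. The Fujiki relation holds on $X'$ \cite{BL}. It shows that $h,E_1,\dots,E_m$ are orthogonal for the Beauville--Bogomolov form and have non-zero squares. Hence $E_1^2\cdots E_m^2h^{2n-2m}\neq0$, and the $\Sigma_i$ have a common point.

On the tangent space at this point, each $I_{\Gamma_i}$ acts faithfully on a symplectic plane and trivially on its orthogonal complement. These planes are distinct and the groups commute, so the planes are mutually orthogonal.
\end{proof}

\section{Curves in the fibres}\label{sec:curves}

The goal of this section is to find a distinguished curve in the general fibre of $\cA$.

\subsection{The discriminant}

\begin{proposition}\label{prop:arr}
The divisor $\Delta$ is not a union of hyperplanes.
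\end{proposition}

\begin{proof}
It is non-empty by Theorem~\ref{thm:known}(3). Suppose that it is a union of hyperplanes, and let $P=\{z=0\}$ be one of them. The function $\psi$ of \eqref{eq:period} is holomorphic on $P$ away from the other hyperplanes, and is defined up to a unit of $\Z$, $\Z[i]$ or $\Z[\zeta_6]$. For $l=2,6,4,6$ in types I--IV, its power $\psi^{-l}$ is therefore a meromorphic section of $\cO_P(lc)$ on that open set, and $lc\le5$.

We claim that $\psi^{-l}$ is holomorphic on all of $P$. For the Hodge metric on $\Omega^1_U\simeq R^1f_*\cO$, the function $\log\|dz\|$ is plurisubharmonic. It is locally bounded above on $B$: the class $dz$ is represented by the contraction of a K\"ahler form with the Hamiltonian field of $z$, and the fibres have constant volume. As $z\to0$, the function $\rho(z)\|dz\|^2$ tends to a constant multiple of $|\psi|^{-2}$. The claim follows from the maximum principle, applied to discs on which $z$ is constant.

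The zeros of $\psi^{-l}$ thus form at most five hyperplanes of $P$, which have a common point $p$. Take a general plane through $p$, with affine coordinates $(z,t)$ centred at $p$. Near $p$, the divisor $\Delta$ cuts on it a union of lines through $p$, and $|\psi|$ is a constant multiple of $|t|^{-c}$.

Put $w=z/t$. On a small bidisc in the coordinates $(w,t)$, the variation is smooth away from $wt=0$. The vector $\delta$ is an eigenvector of both local monodromies, so its Hodge norm is bounded \cite{CKS}. The function $w^{1-c}\omega_\delta(\partial_w)$ is holomorphic in $w$, and its modulus at $w=0$ is a positive constant. By the mean value inequality, the discs on which $t$ is constant have area bounded below for the Hodge metric.

Up to a constant, this area is the integral of $\sigma\wedge\bar\sigma\wedge\kappa^{n-1}$ over the preimage of the disc, for $\kappa$ a K\"ahler form. As $t\to0$, the discs shrink to $p$, and the preimages of the lines containing them converge to an $(n+1)$-dimensional cycle. That cycle gives no mass to $X_p$. So the area tends to zero, a contradiction.
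\end{proof}

\subsection{A root system}
Equip $W$ with a $G$-invariant rational inner product.

\begin{lemma}\label{lem:roots}
The space $W$ is non-zero, and is an orthogonal sum of subspaces $W_j$ permuted transitively by $G$, with one of the following properties.
\begin{enumerate}
\item We have $\dim W_1\le8$.
\item The space $W_1$ is spanned by the vertices $u_0,\dots,u_r$ of a regular simplex centred at the origin, and its stabiliser permutes them up to a common sign.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ turn around a general tangent line to a non-linear component of $\Delta$. Two punctures with the same monodromy $\tau$ undergo a half-twist $\gamma$. On parabolic cocycles, the image of $\gamma-1$ consists of the cocycles $(-\tau u,u,0,\dots,0)$ with $u\in\V_\tau$, and $\gamma$ acts on it as $-\tau$. Since $\gamma$ fixes the coboundaries and $T$, it acts on $W$ as a reflection, or as a rotation of order $3$, $4$ or $6$ in a rational plane $P$.

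Choose an invariant lattice $W_\Z$. If $\gamma$ is a rotation, we may assume that it has order $3$ or $4$. The projection of $W_\Z$ to $P$ lies in $(\gamma-1)^{-1}(W_\Z\cap P)$. The reflection in a shortest vector of $W_\Z\cap P$ acts trivially on the quotient of this lattice by $W_\Z\cap P$, and so preserves $W_\Z$.

In all cases, then, the reflections preserving $W_\Z$ generate a non-trivial Weyl group normalised by $G$. Its roots span $W$, and $G$ permutes its irreducible factors transitively. Factors of rank at least nine are of classical type. In type $A$ we get (2). In types $B$, $C$, $D$ we get (1), by taking the coordinate axes as the $W_j$.
\end{proof}

\subsection{Evaluation maps}\label{sec:eval}
We need the following from \cite[3.2--3.5]{FWZ}. A line is \emph{marked} by lifting it to the $G$-cover which trivialises $W$. For $s$ in a suitable lattice of $W$, each marked line carries a rational section of $\cA$, additive and equivariant in $s$. The pullback of the symplectic form of $\cA$ to the universal marked line contains the lines in its kernel.

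For very general $x$, let $D_x\to\PP(T_xB)$ be the normal $G$-cover given by the marked lines through $x$, and let $h$ be the pullback of the hyperplane class. For $s\ne0$, evaluation at $x$ is a non-constant morphism $e_s\colon D_x\to\cA_x$. The quotient of $D_x$ by the stabiliser of $s$ is the normalised projective conormal variety of $e_s(D_x)$. Finally, as $x$ varies, $\mathrm{Hom}_G(W,\IH^3(D_x))$ is a direct summand of the sum of $\V$ and a constant local system.

Write $a_s=e_s^*a$ for $a\in\V_x$. By irreducibility, $a\otimes s\mapsto a_s$ is injective on $\V_x\otimes W$. Denote the polarisation of $\V$ by $\theta$.

\begin{proposition}\label{prop:curve}
For some $s\neq0$, the image of $e_s$ is a curve.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:known}(3), any morphism of local systems $\V^{\otimes3}\to\mathrm{Hom}_G(W,\IH^3(D_x))$ is a combination of contractions, followed by $a\mapsto(s\mapsto ha_s)$. To give such a morphism, it is enough to define it on $W_1$, equivariantly for the stabiliser. Note also that $h^{n-2}a_s\ne0$ for $a,s\neq0$, by hard Lefschetz.

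Assume first that $r=\dim W_1\le8$. Put $\Theta(a,b)=\sum a_{v_i}b_{v_i}$, where $(v_i)$ is an orthonormal basis of $W_1\otimes\mathbb{R}$. There are constants $\alpha,\beta$ such that, for $s\in W_1$,
\[
\Theta(a,b)\,c_s=h\,\bigl(\alpha\,\theta(a,b)c+\beta\,\theta(b,c)a+\beta\,\theta(c,a)b\bigr)_s .
\]
Let $a$ be holomorphic. Since $\Theta(a,\bar a)^ra_s=0$ and $r\le n-2$, we get $\alpha=\beta$.

If $a,b,c$ are all holomorphic, the form $\Theta(a,b)\wedge c_s$ vanishes. Suppose that the holomorphic forms $c_s$ span at least three dimensions at a general point. Then $\Theta(a,b)=0$, and taking $c=\bar a$ gives $\beta=0$. Otherwise $\Theta(a,\bar a)^3=0$, and taking $c$ orthogonal to $a$ and $\bar a$ gives $\alpha=0$.

So $\Theta(a,\bar a)c_s\bar c_s h^{n-3}=0$ for all holomorphic $a,c$. By positivity $a_s\wedge c_s=0$, as required.

Assume next that Lemma~\ref{lem:roots}(2) holds, and write $a_i=a_{u_i}$, $e_i=e_{u_i}$. The tensor $\sum u_i^{\otimes4}$ gives, for $s=u_i-u_j$,
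\[
a_ib_ic_i-a_jb_jc_j=\alpha\,h\,\bigl(\theta(a,b)c+\theta(b,c)a+\theta(c,a)b\bigr)_s .
\]
Taking holomorphic classes, we find $\wedge^3de_i=\wedge^3de_j$. If these differentials had rank at least four, they would differ by a cube root of unity, against the injectivity above. If they have rank three, they have the same kernel. In all cases the image of $(e_i,e_j)$ has dimension $y\le4$.

Let $\eta$ be the pullback of an ample class on this image. Take $c$ holomorphic and orthogonal to $a,b$, with $\theta(a,b)\neq0$, and multiply the last relation by $\bar c_s\eta^{y-1}h^{n-2-y}$. The left side vanishes for degree reasons, so $\alpha=0$. Thus $a_ib_ic_i$ is independent of $i$. Since $\sum u_i=0$, we get $\sum a_i\bar a_ic_i\bar c_i=0$, and conclude by positivity as before.
\end{proof}

\section{The surface}\label{sec:surface}

We now let $x$ vary, and prove Theorem~\ref{thm:surface}.

\subsection{The construction}
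Fix $s$ as in Proposition~\ref{prop:curve}. Let $\Xi\subset\cA$ be the $(n+1)$-dimensional variety swept out by the curves $e_s(D_x)$. For a general point $\xi\in\Xi$ over $x$, the tangent line to the curve at $\xi$ is a line in $T_x^*B$, and defines a hyperplane $P_\xi\subset B$ through $x$.

By \S\ref{sec:eval}, the sections through $\xi$ lie over the lines through $x$ in $P_\xi$, one over each line. They are tangent to the kernel of the symplectic form restricted to $\Xi$. This restriction is non-zero because $\dim\Xi>n$. So its kernel is a foliation of rank $n-1$, whose leaf through $\xi$ is algebraic and maps birationally onto $P_\xi$.

Let $S_0$ be a smooth projective model of the surface of leaves, on which $\xi\mapsto P_\xi$ induces a morphism $\phi\colon S_0\to B^\vee$. Then $\Xi$ is birational to the universal hyperplane section $\cC\subset S_0\times B$, with fibres $\tC_x$. Since $\cA_x$ is simple, the curve $\tC_x$ generates it. Hence $Y=\phi(S_0)$ is a non-degenerate surface, and $\V\subset\Ho^1(\tC_x)$.

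Decompose $\phi_*\CC$ generically into irreducible local systems $\cL$, which have finite monodromy. By Brylinski's theorem on the Radon transform \cite[\S5]{Bry}, the direct image on $B$ of the intersection complex of $\cL$, pulled back to the universal hyperplane section, is a sum of constant sheaves and of one simple perverse sheaf, which determines $\cL$. For one $\cL$, this simple summand is the intersection complex of $\V$. Comparing hypercohomology gives
\begin{equation}\label{eq:radon}
\IH^2(Y,\cL)_{\mathrm{prim}}\simeq T,\qquad \IH^1(Y,\cL)\simeq\IH^2(B,\V).
\end{equation}
Let $\cS$ be the summand of $\phi_*\omega_{S_0}$ attached to $\cL$. By \eqref{eq:radon} it has a unique section $\sigma_0$ up to scale. By adjunction and Koll\'ar vanishing, $h^0(\cS(1))=n+1$. Therefore
\begin{equation}\label{eq:adj}
\Ho^0(\cS(1))=\sigma_0\cdot\Ho^0(B^\vee,\cO(1)).
\end{equation}

\begin{lemma}\label{lem:rank}
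The local system $\cL$ has rank one and order at most two. If $Y$ is ruled by lines, the double cover defined by $\cL$ has genus one over a general ruling.
\end{lemma}

\begin{proof}
If $Y$ is not ruled, $Y^\vee$ is a hypersurface. By Picard--Lefschetz theory, its meridian is unipotent and $\dim\V_\tau=\operatorname{rk}\cL$. So the rank is one by Theorem~\ref{thm:known}(2).

Suppose that $Y$ is ruled, and form $\cS$ on the corresponding $\PP^1$-bundle, with general fibre $F$ and hyperplane class $H$. Write $\cS|_F=\bigoplus\cO(d_i)$. Since $\sigma_0\ne0$, some $d_i$ is non-negative. So $\cL|_F$ is non-trivial, has no invariants by irreducibility, and all $d_i\ge-1$. By \eqref{eq:adj}, it suffices to show that all sections of $\cS(1)|_F$ extend, since this gives $\sum(d_i+2)\le2$.

If $Y$ is not a cone, $H-F$ is nef and big, and Koll\'ar vanishing applies. If $Y$ is a cone, let $\Sigma$ be the contracted section. An eigenvalue $\zeta\neq1$ of the monodromy of $\cL$ around $\Sigma$ would give a local system on $\Sigma$ with $\deg Y$ further non-trivial punctures. Its cohomology would contribute at least $\deg Y-2>2$ to $\dim\V_\tau$, for $\tau$ around the hyperplane dual to the vertex. So $\cL$ is unramified along $\Sigma$. We conclude by Nadel vanishing on the Galois cover defined by $\cL$, since $H-F-\Sigma/\deg Y$ is nef and big.

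Finally, $\cL$ is isomorphic to its conjugate, because $\V$ is.
\end{proof}

Replace $S_0$ by a resolution of $Y$ if $\cL$ is trivial. Otherwise replace it by an equivariant resolution of the double cover, with involution $\iota$. Put $L=\phi^*\cO(1)$.

\subsection{The irregularity}

\begin{proposition}\label{prop:irr}
If $\cL$ is trivial, then $S_0$ is regular or birational to a simple abelian surface. Otherwise $\Ho^1(S_0)^-=0$.
\end{proposition}

\begin{proof}
We use two consequences of $\dim T\ge5$.
\begin{enumerate}
\item[(a)] Non-zero Hodge substructures of $\Ho^3(X)$ have dimension at least four. Indeed, the Hodge group of $\Ho^3(X)$ is the image of $\mathrm{Spin}(T)$, and the kernel of $\mathrm{Spin}(T)\to\mathrm{SO}(T)$ acts by $-1$ \cite{GKLR}.
\item[(b)] The structure $T$ does not occur in the cohomology of an isotrivial elliptic surface. Indeed, for an elliptic curve $F$, the structure $T\otimes\Ho^1(F)$ is irreducible of level three.
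\end{enumerate}
If $\cL$ is trivial, then $p_g(S_0)=1$, so the irregularity is at most two. It is not one, by (a) and \eqref{eq:radon}. If it is two, then $\chi(\cO_{S_0})=0$, and we conclude by (a) and (b).

Let $\cL$ be non-trivial, put $q^\pm=h^{1,0}(S_0)^\pm$, and suppose that $q^->0$. Then $q^-\ge2$ by (a), so $Y$ is not ruled by Lemma~\ref{lem:rank}.

\smallskip
\emph{Step 1: $2q^-\le\dim\IH^1(B,\wedge^2\V)$.} The two perverse pieces of $\Ho^3(X)$ have the same dimension \cite{SY}. The first contains $\IH^2(B,\V)$. The second is the sum of $\IH^1(B,\wedge^2\V)$ and of invariant classes in the $\Ho^1$ of the normalised fibres over components $\Gamma$ of $\Delta$. By (a), it suffices to show that the $(n-1)$-dimensional abelian part of these fibres has no constant factor of dimension at least two.

The dual $\Gamma^\vee$ lies in $Y$; let $d\le2$ be its dimension. Then $\Gamma$ is covered by linear spaces of dimension $n-1-d$. By the Kronecker--Castelnuovo theorem, a surface which is not ruled and spans more than $\PP^5$ has integral hyperplane sections outside codimension two. Each of these linear spaces therefore defines a generically finite projection of $Y$.

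By Brylinski's theorem, the variable part of the anti-invariant cohomology of its general member is absolutely irreducible, so it has no isotrivial factor. By adjunction, its $(1,0)$-part has dimension at least $n-1-d$. This suffices if $d\le1$. If $d=2$, the hyperplane section acquires a single ordinary node, and the dimension is $n-1$.

\smallskip
\emph{Step 2: $\dim\IH^1(B,\V^{\otimes2})\le2q^+$.} Let $Q$ be the weight-three part of $\Ho^3(\cC_U\times_U\cC_U)$ which is anti-invariant under both involutions. By the Leray sequence, $Q$ contains
\[
\IH^1\bigl(B,(\V\oplus\Ho^1(S_0)^-)^{\otimes2}\bigr)=\IH^1(B,\V^{\otimes2})\oplus\bigl(T\otimes\Ho^1(S_0)^-\bigr)^{\oplus2}.
\]
Remove the diagonal, the graph of $\iota$ and a subset of codimension two. What remains is open in a projective bundle over an open subset of $S_0\times S_0$. The restriction of $Q$ to it comes from $\Ho^3(S_0\times S_0)$, and classes of contracted curves restrict to zero. So this restriction has dimension at most $4q^-\dim T$. The two divisors removed contribute at most one copy of $\Ho^1(S_0)^+$, which proves the bound.

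\smallskip
\emph{Step 3.} We now have $q^+\ge q^-\ge2$ and $h^{2,0}(S_0)^-=1$. So each invariant one-form has zero product with some anti-invariant one, and conversely. There are only countably many irrational pencils. By the Castelnuovo--de Franchis theorem, all one-forms thus come from a single fibration $S_0\to\Sigma$, and $\Sigma/\iota$ has genus $q^+$.

The anti-invariant part of the direct image of the relative canonical sheaf on $\Sigma/\iota$ is a nef bundle $\mathcal{E}$, whose rank is the genus of the fibres. Riemann--Roch gives
\[
1\ge\deg\mathcal{E}+(q^+-1)\operatorname{rk}\mathcal{E}.
\]
So the fibration is elliptic and isotrivial, against (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:surface}}
We claim that $K_{S_0}\cdot L=0$. If not, by \eqref{eq:adj}, the zeros of $\sigma_0$ are base points of the forms spanning $\V^{1,0}$ on $\tC_x$. This is absurd if $\cL$ is trivial and $S_0$ is regular.

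If $\cL$ is non-trivial, these forms make up $\Ho^0(C_x,K+\eta)$, where $C_x=\tC_x/\iota$ and $\eta$ defines the double cover. A base point $p$ forces $\eta=\cO(p)$ or $\eta=\cO(p-p')$. In both cases $C_x$ is hyperelliptic, and the moving part of $|K+\eta|$ is composed with the hyperelliptic pencil. But $C_x$ maps birationally to $Y$.

There remains the case of a blow-up of a simple abelian surface. Write $L=L_0-\sum m_ie_i$, with $e_i$ the exceptional classes. The divisor of $\sigma_0$ cuts on $\tC_x$ a divisor of degree $\sum m_i$ which imposes at most two conditions on the canonical system. By Clifford's theorem $\sum m_i\le4$, so $L^2=2n+2-\sum m_i\ge18$.

Apply Reider's theorem \cite{Re} at a base point of $K+L$ lying on no contracted curve. It gives an effective $E=E_0-\sum a_ie_i$ with $L\cdot E=1$ and $E^2=0$. Then $E_0^2=\sum a_i^2\ge2$, and the Hodge index and Cauchy--Schwarz inequalities give $L\cdot E\ge\sqrt2(\sqrt{34}-4)>1$. This proves the claim.

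Hence the minimal model $S$ is K3 or abelian, and $\phi$ factors through it. The linear system is complete by \eqref{eq:adj}. If $\cL$ is non-trivial then $S$ is K3, since on an abelian surface $\Ho^2(S)^-$ has rank four. \qed

\section{The integral homology of the fibres}\label{sec:lattice}

Put $H=\Ho_1(\tC_x,\Z)$. Let $\beta$ be the operator $1$ in case (J), and $1-\iota$ in case (P). Let $\bar S$ be the contraction of the $L$-trivial curves, and $S^\circ$ its smooth locus. In case (P), let $D\subset Z$ be the branch curve.

If $Y$ is ruled, we are in case (P) and $C$ is rational. Then $Y=\bar S/\iota$ is a rational normal scroll. It is not a cone, because it has Gorenstein index at most two. So $Y\simeq\mathbf{F}_e$, and $e\le4$ since $|-2K_Y|$ has a reduced member. We call this the \emph{scroll case}. In this case, every irreducible curve on $Y$ other than a ruling has degree at least $3$.

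In all cases $Y^\vee$ is a hypersurface. Let $\delta\in H$ be the vanishing cycle at a node of a general $\tC_x$ with $x\in Y^\vee$, and put $\lambda=\beta\delta$. \emph{We scale $\Lambda$ so that $\lambda$ is primitive in it.} The goal of this section is the following.

\begin{proposition}\label{prop:lattice}
\begin{enumerate}
\item In case \textup{(J)}, $S$ has Picard number one and $\Lambda=H\cap\V$.
\item In case \textup{(P)}, the singular points of $\bar S$ are nodes fixed by $\iota$, and no component of $D$ is contracted. Moreover, $\iota$ acts trivially on $\Pic(S)$, and $(1-\iota)H\subset\Lambda\subset H$.
\end{enumerate}
\end{proposition}

If $S$ is abelian, this is immediate. The Picard number is one by \eqref{eq:radon}, the bundle $L$ is very ample by Reider's theorem, and both lattices are generated by the conjugates of $\lambda$.

\subsection{Degenerations in codimension one}

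\begin{lemma}\label{lem:codim1}
Let $\Gamma\subset B$ be a prime divisor parametrising singular curves, and let $x\in\Gamma$ be general. Then $\tC_x$ is reduced. Unless $\Gamma=Y^\vee$ in the scroll case, it has a single non-contracted component. That component stays irreducible in any given connected finite cover of $S^\circ$.
\end{lemma}

\begin{proof}
Let $t$ be the coordinate on a general line through $x$. On this line there is a unique class of type $(2,0)$, so $\partial_t$ corresponds to a constant multiple of $\sigma_0/dt$. By \eqref{eq:period}, $\|\partial_t\|^2=O(|t|^{-2/3})$. Hence $|t|^{-1}|\sigma_0|^2$ is integrable near the general points of $\tC_x$, and the curve is reduced.

The hyperplane section of $Y$ is integral, by the Kronecker--Castelnuovo theorem, or directly in the scroll case. As in Proposition~\ref{prop:irr}, $x$ is then a general member of a linear subsystem defining a generically finite map. Bertini's theorem concludes.
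\end{proof}

So all fundamental cycles are reduced, and each singular point $y$ of $\bar S$ has some type $A_r$. Let $\Phi_y=\Z/(r+1)$ be the first homology of its link. In case (P), a fixed curve appears in $\tC_x$ with even multiplicity, so none is contracted. Consequently, $\iota$ reverses the exceptional chain over each fixed singular point.

Outside the excluded case, a neighbourhood of $\tC_x$ in a general pencil, with the contracted curves removed, has first homology $H/(\tau-1)H$. The torsion subgroup is the sum of the $\Phi_y$ over the singular points on the curve. It is also the component group of the N\'eron model of the Jacobian. In the excluded case $\tau$ is the square of the transvection in $\delta$, and $\delta$ dies as well. Thus, for $S$ a K3 surface,
\begin{equation}\label{eq:h1}
\Ho_1(S^\circ,\Z)=H\big/\bigl\langle(\tau-1)H\text{ for all }\tau,\ \text{conjugates of }\delta\bigr\rangle .
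\end{equation}

\begin{lemma}\label{lem:sandwich}
If $S$ is a K3 surface, then $\beta H\subset\Lambda^+$ and $\Lambda\subset H$.
\end{lemma}

\begin{proof}
Let $M$ be any invariant lattice containing $\lambda$; we show that $\beta H\subset M^+$. Fix a general $x$. Over the lines $\ell$ through $x$, consider the local system of parabolic cocycles $\pi_1(\ell\cap U,x)\to\V_x$. The coboundary of $u$ takes values in $M$ if and only if $u\in M^+$.

Near a line tangent to $Y^\vee$ we have the $M$-valued cocycle $(\lambda,-\lambda,0,\dots,0)$. At the tangent line, two base points $p,p'$ of the pencil collide, and the vanishing sphere on the blown-up surface is the difference $E_p-E_{p'}$ of exceptional curves. Up to sign, our cocycle is the class of $\beta(E_p-E_{p'})$, made into a class relative to $\tC_x$ by the short path from $p'$ to $p$.

Any pair of loops $(\gamma,\gamma')$ of $p,p'$ in $\tC_x$ can be followed by a loop of general pencils. This changes the path, and so adds to the cocycle the coboundary of $\pm\beta(\gamma-\gamma')$. Hence $\beta H\subset M^+$.

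This applies to $\Lambda$. Normalise $\theta$ so that the meridian of $Y^\vee$ is $1\pm\theta(-,\lambda)\lambda$. The dual lattice of $\Lambda$ contains $\lambda$, and the dual of $\beta H$ is $H\cap\V$. Applying the result to the dual of $\Lambda$, we get $(\tau-1)\Lambda\subset H$ for all $\tau$.

By Lemma~\ref{lem:purity}, it remains to show that any $u\in\Lambda_\tau$ lies in $H$, for $\tau$ around a component $\Gamma\neq Y^\vee$. Outside the scroll case, intersection with $u$ defines a character of \eqref{eq:h1} with values in $\Q/\Z$. It vanishes on $\tau$-invariant cycles, so the corresponding cover splits over the main component of $\tC_x$, for $x\in\Gamma$. By Lemma~\ref{lem:codim1} the character is trivial, that is, $u\in H$.

In the scroll case the same argument gives $2u\in H$. Here $H\cap\V_\tau$ is spanned by the cycle over an arc joining two branch points of $\tC_x\to\PP^1$. If $u\notin H$, this pair of points is invariant under monodromy. But one of them lies on a component of $D$ of degree at least $3$, a contradiction.
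\end{proof}

\subsection{The torsor}
The link between torsors under relative Jacobians and Brauer classes is well known for HK fibrations; see \cite{Mar,DMS}. We need a version which allows reducible curves.

Let $\Pi\subset B$ be a general plane, with function field $\mathsf{K}$ and generic curve $\tC_\mathsf{K}$. An inclusion $\Lambda\subset H$ pushes the generic fibre of $f$ over $\Pi$ out to a torsor $X'$ under the Jacobian of $\tC_\mathsf{K}$.

\begin{lemma}\label{lem:torsor}
Scale $\Lambda$ in any way such that $\Lambda\subset H$. Then the class of $X'$ in $\Ho^1(\mathsf{K},\Pic\tC_{\overline{\mathsf{K}}})$ comes from some $\alpha\in\Br(S)$. Moreover, $\Lambda_\tau\subset(\tau-1)H$ for all $\tau$.
\end{lemma}

\begin{proof}
Call the non-contracted components of $\tC_x$ \emph{main}, except, in the scroll case, those lying over rulings. We claim that every $\tC_x$ with $x\in\Pi$ has a main component of multiplicity one.

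In the scroll case, containing a section in $D$ imposes at least four conditions, which proves the claim. Otherwise, suppose that it fails along a subvariety of codimension at most two. The tangent directions to this subvariety vanish on all multiple components, so the hyperplane section is supported on a line. As $Y$ is not ruled, this line is fixed. Then all hyperplanes containing it meet $Y$ only along it, which is absurd.

Since $\Ho^3(\mathsf{K},\mathbb{G}_m)=0$, the class of $X'$ lifts to $\alpha\in\Br(\tC_\mathsf{K})$. For a curve $\Gamma\subset\Pi$, the torsor has a point over the strict henselisation at $\Gamma$, so $\alpha$ dies there. The residue of $\alpha$ along each divisor of $\cC_\Pi$ over $\Gamma$ therefore comes from $\Ho^1(\CC(\Gamma),\Q/\Z)$.

Let $r_\Gamma$ be the residue on the main component. Restricting to the local sections provided by the claim, we see that the $r_\Gamma$ satisfy the reciprocity law at each point of $\Pi$. By the Artin--Mumford sequence \cite{AM}, they come from $\Br(\mathsf{K})$. So we may assume that they all vanish.

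For a contracted curve $E$, the residue along $E\times\Gamma$ is a cyclic cover of the line $\Gamma$. It can ramify only where $\{\text{general point}\}\times\Gamma$ meets another ramified divisor. This happens at most once, in the scroll case, so the cover is trivial. The only remaining divisor is the one formed by the curves over the rulings. It is isomorphic to the K3 surface $S$, so its residue is trivial too. Thus $\alpha\in\Br(\cC_\Pi)=\Br(S)$.

The torsor $X'$ now parametrises $\alpha$-twisted line bundles. Over $\Gamma$, the components of its N\'eron model are labelled by multidegrees, so the Galois group of $\CC(\Gamma)$ fixes each of them. By Theorem~\ref{thm:known}(1), it permutes the components of the fibre of $f$ transitively. Hence the map of component groups $\Lambda_\tau/(\tau-1)\Lambda\to H/(\tau-1)H$ is zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lattice}}
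Let $S$ be a K3 surface, and put $I=(\Lambda+\beta H)/\Lambda\subset\Lambda^+/\Lambda$. By \eqref{eq:h1} and Lemma~\ref{lem:sandwich}, $\beta$ induces a surjection $\Ho_1(S^\circ,\Z)\to I$.

The group $\Ho_1(S^\circ,\Z)$ is a quotient of $\bigoplus\Phi_y$. It acts faithfully and symplectically on a K3 or abelian surface. So it has at most five generators: by \cite{Ni79} in the first case, and because its linear part is cyclic in the second.

For each hyperplane $\Gamma$ dual to the image of a singular point, let $I'_\Gamma\subset I_\Gamma$ be the image of the sum of the corresponding $\Phi_y$. These subgroups generate $I$, and any six of them are independent by Proposition~\ref{prop:indep}. So each prime divides the order of at most five of them, and
\[
I=\textstyle\bigoplus_\Gamma I'_\Gamma .
\]
By Lemma~\ref{lem:torsor}, the surjection from the sum of these $\Phi_y$ onto its image under $\beta$ factors through $I'_\Gamma$. Hence the endomorphism $\beta$ of $\bigoplus\Phi_y$ factors through $\Ho_1(S^\circ,\Z)$. Dually, $\beta\varpi\in\Ho^2(S,\Z)$ for every weight $\varpi$ of the lattice of contracted curves.

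Take for $\varpi$ the fundamental weight at an end of an $A_r$ chain. The square of $\beta\varpi$ is
\[
-\frac{r}{r+1},\qquad -\frac{2r}{r+1},\qquad -\frac{2(r-1)}{r+1}
\]
in case (J), at a non-fixed point in case (P), and at a fixed point, respectively. This is an even integer only at a fixed node. The statements on $\Pic(S)$ now follow from \eqref{eq:radon}.

Each fixed node contributes its own $\tau$-stable summand to $\V_\tau$. By Theorem~\ref{thm:known}(2), each $\Gamma$ thus corresponds to a single node. If $I'_\Gamma\neq0$, we would get a double cover of $\bar S$ branched at one node, which is impossible. So $I=0$. \qed

\section{The Jacobian case}\label{sec:jac}

Here we prove Theorem~\ref{thm:main} in case (J).

By Lemma~\ref{lem:twist}, the class $\alpha$ of Lemma~\ref{lem:torsor} vanishes on the generic fibre of a pencil, so $\alpha=0$. Therefore $X'\simeq\Pic^d(\tC_\mathsf{K})$ for some $d$. Let $P$ be the relative $\Pic^d$ over $U$ if $S$ is K3, and a fibre of its sum map to $S$ if $S$ is abelian. By Proposition~\ref{prop:lattice}, and since rational maps $\Pi\dashrightarrow S$ are constant, the $\cA$-torsors $X$ and $P$ are isomorphic over $\mathsf{K}$.

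Their difference comes from $\Ho^1(U,\Lambda\otimes\Q/\Z)$, and this group injects into $\Ho^1(U\cap\Pi,\Lambda\otimes\Q/\Z)$. The group $\cA(\mathsf{K})$ is finite, because $\IH^1(\Pi,\V)=T$ contains no Hodge class. So the difference vanishes, and $X$ is birational to $P$.

The variety $P$ is birational to the moduli space of semistable sheaves on $S$ with a Mukai vector $\mathbf{v}=(0,L,\chi)$, where we may take $\chi\ne0$. If $S$ is abelian, we take its Albanese fibre instead. The polarisation is generic because $S$ has Picard number one, and $\mathbf{v}^2\ge18$.

If $\mathbf{v}$ is not primitive, this symplectic variety is singular, $\Q$-factorial and terminal \cite{KLS,PR}. Such a variety is not birational to a HK manifold \cite[Proposition 6.5]{GLR}. So $\mathbf{v}$ is primitive, and the variety is a HK manifold of $\mathrm{K3}^{[n]}$-type or $\mathrm{Kum}_n$-type \cite{Yo}. We conclude because birational HK manifolds are deformation equivalent \cite{Hu}. \qed

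\section{The Prym case}\label{sec:prym}

In this section we assume (P), and find a member of $|C|$ which contradicts Proposition~\ref{prop:sat}. Integral vanishing cycles are also used, for double planes, in \cite[\S7]{FWZ}.

Let $\pi\colon S\to Z$ be the quotient map, $K$ the canonical class of $Z$, and $D=\sum D_i\in|-2K|$ the smooth branch curve. Let $g$ be the genus of $C$ and $k=-K\cdot C$, so that
\[
n=g-1+k .
\]
By Proposition~\ref{prop:lattice}, we have $C\cdot D_i>0$ for all $i$, and the $C$-trivial curves are disjoint $(-1)$-curves. Contracting them gives a smooth surface $\bar Z$, on which $C$ is ample and the image $\bar D$ of $D$ is nodal. The Picard number of $Z$ is $22-\dim T\le17$.

\begin{definition}
An irreducible curve on $Z$ is \emph{split} if its preimage is reducible. An effective divisor $A$ is
\begin{enumerate}
\item \emph{essential} if it has a component of odd multiplicity which is neither split nor contained in $D$;
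\item \emph{even} if, for all $i$, the number $A\cdot D_i$ is even, and either $D_i\subset A$ or $A|_{D_i}$ is twice a divisor.
\end{enumerate}
A class $A$ is \emph{trivial} if $\pi^*A\in2\Pic(S)$.
\end{definition}

If $A$ is not essential, then $\pi^*A=M+\iota M\sim2M$ for an effective $M$. So divisors in non-trivial classes are essential. By Nikulin's lemma \cite{Ni75}, a sum of disjoint $(-1)$-curves, at least one and at most seven in number, is non-trivial.

Call $D_i$ \emph{free} if $\Lambda$ contains the cycles over all arcs in $C_x$ which join two points of $C_x\cap D_i$. For a free component, we drop from (2) every condition except the parity of $A\cdot D_i$. This will matter only in \S\ref{sec:scroll}.

\subsection{The obstruction}

\begin{proposition}\label{prop:obs}
No member $C_x$ of $|C|$ is a sum $A+A'$ of two essential divisors with $A$ even.
\end{proposition}

\begin{proof}
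For a subset of $Z$, let $\Ho^-_*$ be the homology of the anti-invariant integral chains on its preimage. For a curve, the torsion subgroup of $\Ho^-_1$ is an $\mathbb{F}_2$-vector space. A basis is given by the Bocksteins $c(\Gamma)$ of the fundamental classes of the non-split components $\Gamma\not\subset D$. Extend $c$ additively, and by zero on the other components. By assumption, $c(A)$ is neither $0$ nor $c(C_x)$.

For a general $t$ near $x$ we have $\Ho^-_1(C_t)/\langle c(C_t)\rangle=H\cap\V$. Specialisation thus gives
\[
\nu\colon\Lambda\longrightarrow\Ho^-_1(C_x)/\langle c(C_x)\rangle .
\]
We claim that $\nu$ kills $\Lambda_\tau$ for every meridian near $x$. If $\tau$ turns around $x'$, then $\nu$ factors through the analogous group for $C_{x'}$, and $\Lambda_\tau$ maps to its torsion subgroup. By Lemma~\ref{lem:codim1}, there are three cases.
\begin{enumerate}
\item The curve $C_{x'}$ is integral. Then the torsion subgroup is zero.
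\item The curve $C_{x'}$ contains the $C$-trivial curve over a node $y$. By Theorem~\ref{thm:known}(2), $H\cap\V_\tau$ has only one $\tau$-invariant surjection onto $\Z/2$, namely the map to $\Phi_y$. It kills $\Lambda_\tau$ by Lemma~\ref{lem:torsor}.
\item We are in the scroll case and $x'\in Y^\vee$. Then $\Lambda_\tau$ is generated by $2\delta$.
\end{enumerate}
This proves the claim.

Let $\cN\subset Z$ be the union of the $C_t$, for $t$ in a small ball around $x$. It retracts onto $C_x$. The map $\pi_1(C_t\setminus D)\to\pi_1(\cN\setminus D)$ is onto. Indeed, the ball is simply connected, and the family of the $C_t\setminus D$ over it has smooth total space and reduced fibres in codimension one.

Since $A$ is even, it meets each connected component of $\cN\cap D$ an even number of times, provided that there are no free components. After perturbing and adding tubes, its class modulo two is represented by a closed real surface in $\cN\setminus D$. The Bockstein of this surface is a torsion class in $\Ho^-_1(\cN\setminus D)$, and it lifts to $\Ho^-_1(C_t\setminus D)$. We obtain
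\[
w\in(1-\iota)H\subset\Lambda\qquad\text{with}\qquad\nu(w)=c(A)\ne0 .
\]
If there are free components, the surface still meets each of them an even number of times, and its Bockstein is a chain with ends there. We first cancel these ends by arcs in $C_t$, whose cycles lie in $\Lambda$, and then argue as before. Again we obtain $w\in\Lambda$ with $\nu(w)=c(A)$.

The class $w$ vanishes in $\Ho_1(\tC_x,\Q)$. A general pencil through $\tC_x$ has a total space with Du Val singularities, so $w\in(\tau_x-1)\V$ by the local invariant cycle theorem. Proposition~\ref{prop:sat} and the claim give $\nu(w)=0$, a contradiction.
\end{proof}

Even divisors will be produced by a dimension count.

\begin{lemma}\label{lem:count}
Let $A$ be a class with $A\cdot D_i=2k_i$ for integers $k_i$. Let $D^-$ be the sum of the $D_i$ with $k_i<0$, and suppose that $\Ho^2(A-D^-)=0$. Then
\[
h^0(A)\ge p_a(A)+\textstyle\sum_i\max(k_i,0).
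\]
Moreover, let $\vartheta$ be an effective square root of $A|_{D_i}$, and suppose that $A|_{D_i}$ is non-special or canonical. Then the squares of the sections of $\vartheta$ form a closed cone of codimension at most $k_i$ in $\Ho^0(A|_{D_i})$.
\end{lemma}

\begin{proof}
Use $h^0(A)\ge\chi(A-D^-)$, the equality $\chi(A)=p_a(A)+\sum k_i$, and Riemann--Roch on the curves $D_i$.
\end{proof}

\subsection{Curves of positive genus}
Assume that $g\ge1$. We shall use that a class $A'$ with $h^2(A')=0$ and $\chi(A')\ge3$ contains an essential divisor. This is Lemma~\ref{lem:app}, proved in the Appendix.

If $D$ is empty, $Z$ is an Enriques surface. It has a half-fibre $A$ with $(C\cdot A)^2\le C^2=2n$ \cite[Corollary 2.7.1]{CD}. The class $A$ is non-trivial and $\chi(C-A)=n+1-C\cdot A\ge3$, so Proposition~\ref{prop:obs} gives a contradiction.

From now on $Z$ is rational. Let $\bar K$ be the pullback of $K_{\bar Z}$. The class $C+\bar K$ is nef and has $g$ sections. If $g=1$, then $C=-\bar K$ and $n\le9$; so $g\ge2$. From $(C+\bar K)^2\ge0$ we get
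\begin{equation}\label{eq:genus}
3(g-1)\ge n-\bar K^2 .
\end{equation}

\subsubsection{The candidates}\label{sec:cand}
Contract successively $(-1)$-curves of minimal degree. Let $e_1,e_2,\dots$ be their total transforms on $Z$, and $m_1\le m_2\le\cdots$ their degrees. By the cone theorem, as long as the Picard number after $j$ contractions is at least three, the class
\begin{equation}\label{eq:nef}
N_j=C+m_{j+1}K-\textstyle\sum_{i\le j}(m_{j+1}-m_i)e_i
\end{equation}
is nef. We shall take
\[
A=-K+\gamma,\qquad A'=C+K-\gamma,
\]
where $\gamma$ is a sum of orthogonal exceptional classes, with all $\gamma\cdot D_i$ even. Then $p_a(A)=1$. If $\gamma\ne0$ and all $D_i$ have genus at most one, Lemma~\ref{lem:count} shows that $|A|$ contains an even divisor.

Put $\mu=C\cdot\gamma$, so that $\chi(A')=g-\mu$ and $h^2(A')=0$. The system $|A'|$ contains an essential divisor in each of the following cases.
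\begin{enumerate}
\item[(a)] We have $g\ge\mu+3$.
\item[(b)] We have $g\ge\mu+1$ and some $C\cdot D_i$ is odd. Indeed, $A'$ is then non-trivial.
\item[(c)] We have $\mu=0$. Indeed, if (a) fails then $g=2$ and $C\cdot A'=2$, so the moving curves in $|A'|$ are rational, hence not split.
\end{enumerate}

By Nikulin's classification \cite{Ni83}, and since the Picard number is at most $17$, there are four possibilities.
\begin{enumerate}
\item Some $D_i$ has genus at least two; or exactly one has genus one and $K$ is non-trivial.
\item All $D_i$ are rational, and $K$ is non-trivial.
\item The curve $D$ consists of two elliptic curves.
\item The curve $D$ consists of one elliptic and four rational curves, and $K$ is trivial.
\end{enumerate}

\subsubsection{Case \textup{(1)}}
Take $\gamma=0$, and let $D_0$ be the component of positive genus. Restriction gives $\Ho^0(-K)\simeq\Ho^0(K_{D_0})$. If $D_0$ is elliptic, the anticanonical divisor is even and essential. Otherwise, each odd theta characteristic $\vartheta$ of $D_0$ gives an even anticanonical divisor. If that divisor is not essential, $\vartheta$ is the restriction of the half of $-\pi^*K$. This excludes at most one $\vartheta$. We conclude by (c).

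\subsubsection{Case \textup{(2)}}
Let $s$ be the number of components of $D$. Then $K^2=-s$ and $s\le\min(7,2k)$. The parities of the $\gamma\cdot D_i$ impose $s-1$ conditions. So the admissible sums of classes among $e_1,\dots,e_{s+1}$ contain a plane over $\mathbb{F}_2$. The three non-zero elements $\gamma$ of this plane give classes $-K+\gamma$ whose sum is $K$ modulo two. One of these classes is therefore non-trivial, and we choose it.

Put $m=m_{s+1}$ and $\mu_0=m_1+\dots+m_{s+1}\ge\mu$. By (c), we may assume that $m\ge1$. Squaring \eqref{eq:nef} gives
\begin{equation}\label{eq:id}
2(g-\mu_0)-2=(2m-1)k-2m+\textstyle\sum_{i\le s}m_i(2m-2-m_i)+N_s^2 .
\end{equation}

Let $m\ge2$. The right side is at least $-1$, so $g\ge\mu_0+1$. By (b), we may assume that all $C\cdot D_i$ are even, and then $s\le k$. If $k=1$, we have $m_1\ge1$: otherwise $\bar Z$ would carry an anticanonical curve of degree one, which would be a line of arithmetic genus one. It follows that the right side of \eqref{eq:id} is at least $4$, unless $k=m=2$, or $k=1$ and $m\le3$. In these exceptional cases $\mu_0\le6$ and $g\ge9$. So (a) always applies.

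Let $m=1$. Then $N_s=C+\bar K$ and $\mu_0=1-\bar K^2$. If $N_s^2>0$, then $N_s^2\ge h^0(N_s)-2=g-2$, and \eqref{eq:id} gives $g\ge k+\mu_0-1$. This is (a) if $k\ge4$. If $k\le3$, then $g\ge8$ and $\mu_0\le7$, with $\mu_0\le4$ when all $C\cdot D_i$ are even. So (a) or (b) applies.

Finally, let $m=1$ and $N_s^2=0$. Then $N_s=(g-1)F$ for a conic bundle on $\bar Z$, whose fibres have at most two components. Every connected component of $\bar D$ contains a horizontal curve, so $\mu_0=1+\chi(\cO_{\bar D})\le5$. By \eqref{eq:genus}, we have $g-1>\mu$, unless $g-1=\mu=5$. The $e_i$ of degree one lie in distinct fibres. Hence $|A'|$ has a member containing with multiplicity one either a general fibre, or five curves $F-e_i$. In the second case $D$ has four horizontal components, so these five curves are not all in $D$. This member is essential.

\subsubsection{Case \textup{(3)}}
Here $Z$ is a rational elliptic surface and $D$ consists of two fibres. We have $k=C\cdot D_i\ge3$, since $|C|$ is birational. Take $\gamma=e_1+e_2$. As $K$ is trivial and $\gamma$ is not, $A$ is non-trivial.

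Intersecting $N_1$ with the effective class $-K+e_1$ gives $m_2-m_1\le k$. Squaring \eqref{eq:nef}, we get
\[
2g-2\ge(2m_2-1)k-(m_2-m_1)^2\ge(\mu-1)k .
\]
For $\mu\ge4$, this gives (a) if $k\ge4$, and (b) if $k=3$. For $\mu=2,3$, it gives (a) because $g-1+k\ge10$. For $\mu=1$, (a) follows from \eqref{eq:genus}. For $\mu=0$, use (c).

\subsubsection{Case \textup{(4)}}
The elliptic component $D_0$ is a fibre of an elliptic fibration on $Z$, and $K^2=-4$. The rational components $R_0,\dots,R_3$ come from a reduced fibre of the relatively minimal model, of type $\mathrm{I}_4$ or IV. In type $\mathrm{I}_4$, the class $-K$ would be the sum of the $R_i$ and of four disjoint $(-1)$-curves, hence non-trivial. So the fibre on $Z$ is
\[
3R_0+4(E_1+E_2+E_3)+R_1+R_2+R_3,
\]
where the $(-1)$-curve $E_i$ joins $R_0$ to $R_i$. Putting $\varepsilon=\sum C\cdot E_i$, we get $k\ge5+2\varepsilon$. All other fibres are irreducible. Every horizontal curve of negative square is a $(-1)$-curve which meets $D_0$ and one of $R_1,R_2,R_3$.

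Follow the contractions of \S\ref{sec:cand} until a second horizontal curve $e'$ is contracted, at a step of degree $m$. Let $e$ be the first one. Take $\gamma=e+e'$ if they meet the same $R_i$, and $\gamma=e+e'+E_i+E_j$ if they meet $R_i\ne R_j$. Then $A$ is non-trivial, and $\mu\le C\cdot e+m+\varepsilon$ with $C\cdot e\le m$.

Suppose that $m=0$. Then $\bar K^2\le8$, and $\mu\le\varepsilon$. By (c), we may assume that $\mu>0$ for every choice of two $C$-trivial horizontal curves. So each $R_i$ meets at most one of them, and $\bar D$ contains no cycle. Hence $\bar K^2=-\chi(\cO_{\bar D})\le0$. We get $2g-2\ge k\ge2\mu+5$, and (a) applies.

Suppose that $m\ge1$, and let $v$ be the number of $C$-trivial curves. They are among $e,E_1,E_2,E_3$. By \eqref{eq:nef}, the class $C+m\bar K$ is pseudo-effective. Intersecting it with $C+\bar K$ gives
\[
2g-2\ge m(k+4-v).
\]
This is at least $2\mu+3$ in each of the following cases: $C\cdot e=0$; or $m\ge2$ and $v\le3$; or $v\le2$. In the only remaining case $m=1$, $\varepsilon=0$ and $\mu\le2$, and \eqref{eq:genus} gives $g\ge5$. So (a) always applies.

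\subsection{Rational curves}\label{sec:scroll}
We are left with the scroll case $\bar Z=\mathbf{F}_e$. Let $F$ be the class of a ruling and $\Sigma$ a minimal section. Here $\iota$ acts as $-1$ on $H$, and $2H\subset\Lambda\subset H$.

If $\Lambda=2H$, Lemma~\ref{lem:torsor} applies to $\frac12\Lambda$. At $Y^\vee$ it gives $\delta\in2\Z\delta$, which is absurd. So some $\Lambda_\tau$ is not contained in $2H$. By the same lemma, it is generated by the vanishing cycle at a tangency with a horizontal component of $D$. By uniform position, this component is free.

Write $D=D'+D''$, with $D'$ the sum of the free horizontal components, and put $j=F\cdot D''\le3$. It suffices to find an even essential $A$ such that $C-A-F$ is effective.

\subsubsection{Three simple cases}
If $j=0$, let $A$ be the sum of two general rulings. If the horizontal part of $D''$ is an irreducible bisection, take the rulings through two of its ramification points. If $D''=\Sigma$, take $\Sigma$ plus two general rulings. We exclude these cases from now on. Then $D''$ can have an irrational component $D_0$ only if $j=3$.

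\subsubsection{Choice of the class}
Consider the dual graph of $\bar D$, whose edges are the $C$-trivial curves. It has at most seven vertices, since four vertical components would give Picard number $18$. It is connected, except that $\Sigma$ is isolated if $e=4$. If it has no cycle, then $D$ is the union of $\Sigma$ and of a curve $D_0\subset D''$ of genus at least nine.

Choose a spanning forest containing a spanning forest of $\bar D''$. Unless $D''$ has a component of genus at least two, add one more edge, inside $\bar D''$ if possible. Put $t=1$ if $e<4$. If $e=4$, take $t\in\{1,2\}$ congruent to $C\cdot\Sigma$ modulo two. For a suitable sum $\gamma$ of chosen edges, the class
\[
A=C-tF-\gamma
\]
has even degree on all $D_i$. If an edge was added, there are two choices of $\gamma$. They differ by a cycle of length at most seven, which is non-trivial. So in that case we can take $A$ non-trivial. The class $A$ is effective, because $h^0(C-tF)\ge8$.

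We check that $A\cdot D'>0$. For $j\le2$, the choice of the edges gives $\gamma\cdot D'\le8-j$, with strict inequality if $e=4$. On the other hand,
\[
C\cdot D'\ge n-1+(2-j)(n-1+e)/2,
\]
and $n\ge11$ if $e=4$. This exceeds $t(4-j)+\gamma\cdot D'$.

For $j=3$, the curve $D'$ is a section, $C\cdot D'=(n-1+\bar D'^2)/2\ge3$, and $(C-A)\cdot D'\le5$. The last number is at most $2$, unless $\bar D''$ is disconnected or has arithmetic genus at most one. In those cases $\bar D'^2\ge4$, so that $C\cdot D'\ge7$.

\subsubsection{Choice of the divisor}
We have $p_a(A)=0$ and $A\cdot D'\ge2$. By Lemma~\ref{lem:count}, $h^0(A)$ exceeds the number of conditions needed to make a member of $|A|$ even along $D''$, provided that the lemma applies on $D_0$.

If $D_0$ exists, then $j=3$ and $A+K+D'$ is a vertical class. It has degree $A\cdot D'-2\ge0$ on $D'$, and is a sum of rulings and of $(-1)$-curves or their complements in rulings. Its restriction to $D_0$ is $A|_{D_0}-K_{D_0}$. So $A|_{D_0}$ is canonical, or has degree at least twice the genus of $D_0$. In both cases it has effective square roots, and has several if the genus is at least two.

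We thus obtain an even divisor in $|A|$. If the class $A$ is non-trivial, the divisor is essential. Otherwise $D_0$ has genus at least two. No member of $|A|$ contains $D_0$, so all square roots but at most one give an essential divisor, as in Case (1).

This contradicts Proposition~\ref{prop:obs}. The proofs of Theorems~\ref{thm:prym} and~\ref{thm:main} are complete. \qed

\section{Appendix}

We keep the notation of Section~\ref{sec:prym}.

\begin{lemma}\label{lem:app}
Let $A'$ be a class on $Z$ with $h^2(A')=0$ and $\chi(A')\ge3$. Then a general member of $|A'|$ is essential.
\end{lemma}

\begin{proof}
Suppose not. Then the moving components are split. By Bertini's theorem, the moving part is $j\Gamma$, for a complete pencil $|\Gamma|$ and $j=h^0(A')-1\ge2$. We have $\pi^*\Gamma\sim2M$ with $M$ nef. Here $M^2=0$, since otherwise $h^0(\Gamma)\ge3$. So $\Gamma$ is an elliptic fibre, and $D$ is vertical.

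Let $R$ be a horizontal fixed component. There is no split smooth rational curve, since the two components of its preimage would be linearly equivalent. Hence $\chi(R)=p_a(R)+\frac12D\cdot R\ge1$. The inequality
\[
j+1\ge\chi(j\Gamma+R)=\chi(R)+j\,\Gamma\cdot R
\]
shows that $R$ is a section and a $(-1)$-curve. It is not split, so its multiplicity is even. But $\chi(j\Gamma+2R)=2j>j+1$.

So $A'$ is vertical. By Zariski's lemma $(A'+\frac14D)^2\le0$, which gives $\chi(A')\le1-K^2/8<3$, a contradiction.
\end{proof}

\end{document}
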